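\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sS}{{\mathsf s}}
\newcommand{\fF}{{\mathsf f}}
\newcommand{\err}{{\rm err}}

\title{$h$-fold sums of $h$-fold products in an arbitrary field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

We first fix some notation. If $A$ is a finite set of non-zero elements of a
field, then $kA$ is its $k$-fold sumset and $A^{(k)}$ is its $k$-fold product
set. Thus $hA^{(n)}$ consists of the sums of $h$ products, each having $n$
factors from $A$. We write $\F_A$ for the subfield generated by the ratios
$a/a'$, with $a,a'\in A$. All logarithms are natural.
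\bigskip

Erd\H os and Szemer\'edi \cite{es} discovered that a set of integers cannot
have both few sums and few products, and Bourgain and Chang \cite{bc} showed
that the growth becomes unbounded when the two operations are iterated. For real
sets with $|A^{(2)}|\leq |A|^{1+\eps}$, where $\eps$ is small in terms of $h$,
Croot and Hart \cite{ch} proved that
$$
|hA|\ \geq\ |A|^{\Omega(\log h)}\quad{\rm and}\quad
|hA^{(2)}|\ \geq\ |A|^{\Omega((h/\log h)^{1/3})}.
$$
Their second exponent is a power of $h$, and it comes from polynomials with few
terms that vanish to high order at $1$. Much more is now known in characteristic
$0$. The real Bourgain--Chang theorem follows from work of Mudgal \cite{mudgal}
and of Gowers, Green, Manners and Tao \cite{ggmt}; limits to it were found by
Bloom, Sawin, Schildkraut and Zhelezov \cite{bssz}; and Garaev and Konyagin
\cite{garaev} have recently studied how few summands and factors are needed to
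make $|hA^{(n)}|\geq |A|^m$ for $A\subseteq\C$.

The argument of Croot and Hart starts from two elements of $A$ that are close
together. In a finite field there is no absolute value with which to say this,
and the known bounds there have remained logarithmic in $h$. Glibichuk and
Konyagin \cite{gk} proved that if $A\subseteq\F_p$ and $|A|>p^{1/(m-\eps)}$, then
$hA^{(m)}=\F_p$ for some $h=O_\eps(4^m)$.

When $A$ is a multiplicative subgroup $G$, the extreme case of a set with few
products, this is Waring's problem. Cochrane and Cipra \cite{cc} showed that if
$G$ is the group of non-zero $k$th powers in $\F_q$, and $G$ generates the field,
then $633(2k)^{\log 4/\log|G|}$ summands suffice. This is of order $4^m$ when
$|G|=q^{1/m}$. There are sharper results for large subgroups \cite{chps}, and for
very small ones there is Konyagin's bound of $O_\eps((\log p)^{2+\eps})$ summands,
valid in $\F_p$ when $|G|\geq\log p$ \cite{konyagin}. But as far as we know, every
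published bound that is uniform in $p$ is exponential in $m$, while counting shows
only that about $m$ summands are necessary.

In this paper we replace the exponential by a polynomial, for all sets and in all
fields.

\begin{theorem} \label{main1}
There is an absolute constant $C$ such that the following holds for all integers
$m\geq 2$ and $h\geq m^C$: if $A$ is a finite set of non-zero elements of any
field, and $|A|\geq m^C$, then
$$
|hA^{(h)}|\ \geq\ \min\big(|A|^m,\ |\F_A|\big).
$$
\end{theorem}

In particular, if $A\subseteq\F_p^*$ and $|A|\geq\max(p^{1/m},m^C)$, then
$hA^{(h)}=\F_p$. For subgroups the products disappear, and we get a polynomial
bound in Waring's problem over every finite field.

\begin{theorem} \label{main2}
There is an absolute constant $C$ such that the following holds: if $G$ is a
subgroup of $\F_q^*$ lying in no proper subfield, and $|G|\geq(2\log q)^C$, then
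$$
hG\ =\ \F_q\quad{\rm for\ some}\quad h\ \leq\ \Big({2\log q\over\log|G|}\Big)^C.
$$
\end{theorem}

\subsection{Some remarks}

Apart from the value of $C$, Theorem \ref{main1} is best possible. The set
$hA^{(h)}$ always lies in a dilate of $\F_A$. For a subgroup we have
$|hG|\leq|G|^h$, so $h\geq m$ is needed. And for the $N$th roots of unity in $\C$
we have $|hG|\leq(h+1)^N$, so $|A|$ has to grow with $m$.

Our constant $C$ is very large, and we cannot reach $h=m^{1+o(1)}$. We use
$m^{O(1)}$ factors, where \cite{gk} uses only $m$. We do not prove a
Bourgain--Chang theorem for finite fields, and we claim no improvement on
\cite{garaev} for complex sets.
\bigskip

Here is the plan of the proof. Suppose that all short sums of products have small
entropy. We first show that this remains true if exponentially large integer
coefficients are allowed (Lemma \ref{integer_lemma}). As in \cite{ch}, the tool is
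a family of polynomials vanishing to high order at $1$. To do without an absolute
value, we need the quotients of these polynomials to be short as well, and such a
family is built in Lemma \ref{chain_lemma}. Once integer coefficients are free, we
can arrange invariance under small integer dilations. This is a substitute for
bounded torsion in a Freiman--Ruzsa argument (Lemma \ref{decrement_lemma}), and it
leads to something very near an additive subgroup. We then make this subgroup
nearly invariant under $A$ (Lemma \ref{median_lemma}), and show that no such
subgroup exists (Lemma \ref{field_lemma}).

Several ideas are borrowed. The use of Dobrowolski's theorem on integer
recurrences in Lemma \ref{weight_lemma} follows Konyagin \cite{konyagin}, and that
lemma is akin to Smith's construction of integer polynomials of prescribed size
\cite{smith}. The sum and fibre operations, and inequality (\ref{fibring}), come
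from \cite{ggmt}. Lemma \ref{median_lemma} is an entropy version of the familiar
principle that the canonical minimizer of a submodular function inherits its
symmetries; for almost invariant subspaces, compare \cite{kp}. The ratio set
argument in Lemma \ref{field_lemma} goes back to \cite{bkt}, \cite{gk} and
\cite{li}.

\section{Preliminary lemmas and results} \label{prelim}

We will use the following theorem of Dobrowolski \cite{dob}, in a weakened form.

\begin{theorem} \label{dob_theorem}
A non-zero algebraic number of degree $d$ that is not a root of unity has absolute
logarithmic height $\gg d^{-2}$.
\end{theorem}

We also need Banaszczyk's transference theorem \cite{ban}, combined with the fact
that a lattice is generated by its vectors of length at most twice the covering
radius.

\begin{theorem} \label{ban_theorem}
If every non-zero vector in the dual of an $n$-dimensional Euclidean lattice has
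length at least $\eps$, then the lattice is generated by vectors of length at most
$n/\eps$.
\end{theorem}

Finally, let $\Phi_q$ be the $q$th cyclotomic polynomial. Its discriminant divides
$q^{\varphi(q)}$. For $q<q'$, the resultant of $\Phi_q$ and $\Phi_{q'}$ is
$\pm\ell^{\varphi(q)}$ if $q'/q$ is a power of a prime $\ell$, and is $\pm1$
otherwise \cite{apostol}.

\subsection{Polynomials}

Integrals are taken over the unit circle, with total mass $1$. The {\it length} of
a polynomial is the sum of the absolute values of its coefficients.

\begin{lemma} \label{weight_lemma}
Let $\Lambda$ be a sufficiently large integer, and let $u$ be a real function on
the unit circle with
$$
u(\bar z)=u(z),\qquad |u(z)|\leq\Lambda,\qquad |u(z)-u(z')|\leq\Lambda|z-z'|.
$$
Suppose that, for each $q\leq\Lambda^{20}$, the mean of $u$ over the primitive
$q$th roots of unity is at least $-21\log\Lambda$. Put
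$\|f\|_u=(\int|f|^2e^{-2u})^{1/2}$. Then for some $n=\Lambda^{O(1)}$, the additive
group of integer polynomials of degree at most $n$ is generated by polynomials with
$\|f\|_u\leq\Lambda^{O(1)}$.
\end{lemma}

\noindent {\bf Proof of the lemma.} We begin by finding one polynomial of small
norm. Let $\bar u=\int u$. Taking $q$ to be a prime near $\Lambda^2$ in the
hypothesis gives $\bar u\geq-O(\log\Lambda)$. The Fej\'er mean of $u$ of order
$\Lambda^2$ is within $O(1)$ of $u$. It equals $\bar u+{\rm Re}\,Q$, where $Q$ is a
real polynomial of degree at most $\Lambda^2$ with $Q(0)=0$, and $|Q|\leq2\Lambda^3$
on the circle. Truncating the power series for $e^Q$ after $20\Lambda^3$ terms gives
a real polynomial $Q_1$ of degree at most $20\Lambda^5$, with $Q_1(0)=1$ and
$|Q_1|\leq2|e^Q|\ll e^{u-\bar u}$. So $\|Q_1\|_u\leq\Lambda^{O(1)}$.

Let $r=20\Lambda^6$. The distance from $z^t$ to the span of $z^{t+1},\dots,z^r$ is at
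most $\|Q_1\|_u$ if $t\leq r-20\Lambda^5$, and is always at most $e^\Lambda$. So the
lattice of integer polynomials of degree at most $r$ has covolume $\Lambda^{O(r)}$.
By Minkowski's theorem it contains some $P\neq0$ with
$$
\|P\|_u\ \leq\ B\ =\ \Lambda^{O(1)}.
$$
Dividing by a power of $z$, we may assume $P(0)\neq0$.
\bigskip

Let $n\geq r^4$ be a power of $r$, to be fixed below. For a sequence $b=(b_t)$, write
$\langle b,\sum f_tz^t\rangle=\sum b_tf_t$. Suppose that $b\in\Z^{n+1}$ is non-zero,
that $\eps<\min(1,1/B)$, and that
\begin{equation} \label{dual}
|\langle b,f\rangle|\ \leq\ \eps\|f\|_u
\end{equation}
for all real $f$ of degree at most $n$. Since $u(\bar z)=u(z)$, this also holds for
complex $f$. By Theorem \ref{ban_theorem}, it is enough to show that
$\eps\geq\Lambda^{-O(1)}$.

By (\ref{dual}) we have $|b_t|\leq e^\Lambda$, and the integers
$\langle b,z^tP\rangle$, $0\leq t\leq n-\deg P$, all vanish. So $b$ extends to a
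two-sided linear recurrence sequence. Its minimal polynomial $M\in\Z[z]$, taken
primitive, is non-constant and divides $P$. For a root $\alpha$ of $M$, put
$$
\gamma_\alpha\ =\ \langle b,M/(z-\alpha)\rangle.
$$
Then $\langle b,fM/(z-\alpha)\rangle=f(\alpha)\gamma_\alpha$ for every Laurent
polynomial $f$, and so $\gamma_\alpha\neq0$ by minimality.

The coefficients of $M/(z-\alpha)$ are algebraic integers, by Gauss's lemma. They are
at most $2^r$ times the Mahler measure of $P$, which is at most $e^\Lambda B$. Hence
$\gamma_\alpha$ and $\alpha^{n-r}\gamma_\alpha$ are non-zero algebraic integers, all of
whose conjugates are at most $e^{O(r)}$ in size. So $\alpha$ has height $O(r/n)$, and by
Theorem \ref{dob_theorem} it is a root of unity. Thus
$$
M\ =\ \pm\prod_{q\leq2r^2}\Phi_q^{m_q}.
$$

Choose $q$ to maximize $qm_q$, and write $m=m_q\geq1$. For a primitive $q$th root of
unity $\zeta$, let $a_\zeta$ be the value of $M(z)/(z-\zeta)^m$ at $z=\zeta$. We use the
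facts about discriminants and resultants quoted above, the inequality
$m_{q'}\leq mq/q'$, and the inequality $\varphi(q)/\varphi(q/\ell^s)\geq\ell^s/2$. They
show that the mean of $\log|a_\zeta|$ is at most
$$
m\log q\ +\sum_{\ell^s\leq2r^2}{m\log\ell\over\ell^s}\ +\sum_{\ell^s|q}2m\log\ell
\ \leq\ C_0m\log r,
$$
where $\ell^s$ runs over prime powers, and $C_0\geq6$ is an absolute integer constant.

Now take $\sigma=r^{-C_0}$ and $n=r^{2C_0+3}$, and apply (\ref{dual}) to
$$
f(z)\ =\ {M(z)\over z-\zeta}\Big({1+z/\zeta\over2}\Big)^{n-r},
$$
for which $\langle b,f\rangle=\gamma_\zeta$. Distinct roots of $M$ are at least $r^{-4}$
apart. So for $|z-\zeta|\leq\sigma$ we have
$$
|f(z)|e^{-u(z)}\ \leq\ 4|a_\zeta|\sigma^{m-1}e^{-u(\zeta)}.
$$
On the rest of the circle the left side is at most $2^re^\Lambda e^{-(n-r)\sigma^2/8}$,
which is smaller still because $|a_\zeta|\geq r^{-4r}$. Therefore
$|\gamma_\zeta|\leq4\eps|a_\zeta|\sigma^{m-1}e^{-u(\zeta)}$. The $\gamma_\zeta$ are the
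conjugates of a non-zero algebraic integer, so taking geometric means gives
$$
1\ \leq\ 4\eps\,r^{C_0m}\sigma^{m-1}\Lambda^{21}\ =\ 4\eps\,r^{C_0}\Lambda^{21},
$$
as required.
\hfill $\blacksquare$
\bigskip

Let $\Pi_k(z)=\prod_{a=1}^k(1-z^a)$, with $\Pi_0=1$. The quotients $\Pi_i/\Pi_k$ can be
exponentially long. The next lemma makes all of them short at once, using one correcting
factor for $i$ and one for $k$, neither of which vanishes at $1$.

\begin{lemma} \label{chain_lemma}
For every sufficiently large $j$ there are $f_k,f_k^*\in\Z[z]$, $0\leq k\leq j$, with
$f_0^*=1$ and $f_k(1)=f_k^*(1)=1$, such that all the polynomials
$$
P_{k,i}\ :=\ f_k^*f_i\,\Pi_i/\Pi_k,\qquad0\leq k\leq i\leq j,
$$
have degree and length at most $j^{O(1)}$.
\end{lemma}

Note that $P_{k,k}(1)=1$, and that $(1-z)^{i-k}$ divides $P_{k,i}$.
\bigskip

\noindent {\bf Proof of the lemma.} For $q\nmid a$, let $e_q(a)$ be the geometric mean of
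$|1-\zeta^a|$ over the primitive $q$th roots of unity $\zeta$. For $q\,|\,a$, let
$e_q(a)=a$. Each $e_q(a)$ is at least $1$, and $e_q(1)\cdots e_q(q-1)=q$. The number
$$
c_{k,q}\ :=\ e_q(1)\cdots e_q(k)
$$
is the geometric mean of the values of $|\Pi_k(z)/(z-\zeta)^{\lfloor k/q\rfloor}|$ at
$z=\zeta$.

Let $\delta=j^{-10}$. If $z$ is within $2\delta$ of a root of unity $\zeta$ of order
$q\leq j$, then $\zeta$ is unique, and we put
$$
v_k(z)\ =\ \min\Big(1,\ 2-{|z-\zeta|\over\delta}\Big)\cdot
\log\big(c_{k,q}|z-\zeta|^{\lfloor k/q\rfloor}\big).
$$
On the rest of the circle, put $v_k=0$. If $i\geq k$ and
$d=\lfloor i/q\rfloor-\lfloor k/q\rfloor$, then
$c_{i,q}/c_{k,q}\leq j^dq^{d+1}\leq j^{2d+1}$. So, away from the singular points,
\begin{equation} \label{monotone}
v_i-v_k\ \leq\ \log j.
\end{equation}

The function $u_k=v_k-\log|\Pi_k|$ extends continuously to the whole circle, and its size
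and Lipschitz constant are at most some $\Lambda=j^{O(1)}$. We check that both $u_k$ and
$-u_k$ satisfy the remaining hypothesis of Lemma \ref{weight_lemma}.

For $q\leq j$, the mean of $u_k$ over the primitive $q$th roots is $0$, by the choice of
$c_{k,q}$. Now let $j<q\leq\Lambda^{20}$. The mean of $\log|\Pi_k|$ is $\log c_{k,q}$,
which lies in $[0,\log q]$. A primitive $q$th root is at least $1/(qj)$ from every root of
unity of order at most $j$. So $|v_k|\ll j\log q$ there, and $v_k$ vanishes at all these
roots unless $qj\delta\gg1$. In that case it is non-zero at
$O(j^2(\delta q+1))=O(j^3\delta q)$ of them. Since $q/\varphi(q)\ll\log q$, the mean of
$|v_k|$ is $O(j^{-6}\log^2q)$, which is at most $1$ for large $j$. The hypothesis follows.

So for each $k$ we get two generating families, consisting of polynomials $f$ with
$\|f\|_{u_k}\leq j^{O(1)}$, and of polynomials $f^*$ with $\|f^*\|_{-u_k}\leq j^{O(1)}$. For
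any $f,f^*$ and $i\geq k$, (\ref{monotone}) and the Cauchy--Schwarz inequality give
\begin{equation} \label{pairing}
\int\Big|f^*f{\Pi_i\over\Pi_k}\Big|\ =\ \int|f^*|e^{u_k}\cdot|f|e^{-u_i}\cdot e^{v_i-v_k}
\ \leq\ j\,\|f^*\|_{-u_k}\|f\|_{u_i}.
\end{equation}
As all degrees are $j^{O(1)}$, this bounds lengths as well.

In each family, the values at $1$ have greatest common divisor $1$. By (\ref{pairing}) with
$i=k$, these values are bounded by some $J=j^{O(1)}$. So some integer combination of the
family, with coefficients of total size at most $2J^2$, takes the value $1$ at $1$. We let
$f_k$ and $f_k^*$ be these combinations, except that we take $f_0^*=1$, as we may since
$u_0=0$. A last use of (\ref{pairing}) finishes the proof.
\hfill $\blacksquare$

\subsection{Entropy}

Fix a field $\F$. All random variables take finitely many values. A {\it source} $V$ is an
$\F$-valued random variable together with a side variable, and $H(V)$ denotes the entropy of
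the first conditional on the second. We identify a source with the distribution of its
conditional law, which is a random probability measure on $\F$. In a sum of sources the
summands are always independent copies, and we condition on all their side variables. Put
$$
\kappa(V\to W)\ =\ H(V+W)-H(W).
$$
This is the mutual information between $V$ and $V+W$. For $\lambda,\lambda'\in\F$ we have
\begin{eqnarray}
\kappa(V\to W+W') &\leq& \kappa(V\to W), \label{k1}\\
\kappa(V+V'\to W) &\leq& \kappa(V\to W)+\kappa(V'\to W), \label{k2}\\
\kappa(V\to W) &\leq& \kappa(V\to W')+\kappa(W'\to W), \label{k3}\\
\kappa(\lambda V\to\lambda W) &\leq& \kappa(V\to W), \label{k4}\\
\kappa((\lambda+\lambda')V\to W+W') &\leq& \kappa(\lambda V\to W)+\kappa(\lambda'V\to W').
\label{k5}
\end{eqnarray}
Here (\ref{k1}) and (\ref{k4}) are instances of data processing, and (\ref{k2}) and
(\ref{k3}) follow from (\ref{k1}). For (\ref{k5}), note that if $X,Y,Y'$ are independent, then
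$\lambda X+Y$ and $\lambda'X+Y'$ are conditionally independent given $X$. So the information
they jointly carry about $X$ is at most the right side, and the information in their sum is
no greater.

We also put
$$
\Delta(V)=\kappa(V\to V),\qquad\rho(V,W)=2H(V+W)-H(V)-H(W).
$$
By (\ref{k3}), $\rho$ obeys the triangle inequality, and $\rho(V,W)\geq|H(V)-H(W)|$.

The {\it fibre} $\fF(V,W)$ is the source $V$, further conditioned on the value of $V+W$. Its
entropy is $H(V)+H(W)-H(V+W)$. Write $\sS V=V+V$ and $\fF V=\fF(V,V)$, so that
$$
H(\sS V)=H(V)+\Delta(V),\qquad H(\fF V)=H(V)-\Delta(V).
$$
Since $H(V+\fF V)\leq H(\sS V)$, we have
\begin{equation} \label{moves}
\kappa(V\to\fF V)\leq2\Delta(V),\qquad\rho(V,\fF V)\leq3\Delta(V),\qquad
\rho(V,\sS V)\leq3\Delta(V),
\end{equation}
the last by (\ref{k1}) and (\ref{k2}). For independent copies $X_1,\dots,X_4$ of $V$, we have
$$
H(\sS\fF V)=H(X_1+X_3\,|\,X_1+X_2,X_3+X_4)\ \leq\ H(X_1+X_3\,|\,X_1+\cdots+X_4)=H(\fF\sS V),
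$$
which is to say that
\begin{equation} \label{fibring}
\Delta(\sS V)+\Delta(\fF V)\ \leq\ 2\Delta(V).
\end{equation}

Let $\beta(V)$ be the largest total variation distance between the distributions of the
random measures $V$ and $cV$, over the integers $|c|\leq300$ that are non-zero in $\F$. Let
$\err(V)$ be $\beta(V)$ times the logarithm of the largest support size of a conditional law
of $V$. Each of $\sS$ and $\fF$ commutes with dilation and uses two copies of $V$, so it
multiplies $\err(V)$ by at most $4$. Also, for integers $|c_i|\leq300$,
\begin{equation} \label{invisible}
H(c_1V+\cdots+c_rV)\ \leq\ H(V+\cdots+V)+r^2\,\err(V),
\end{equation}
with $r$ summands on the right. Indeed, the terms with $c_i=0$ in $\F$ may be replaced by $V$
without lowering the entropy. After that, the two sides average the same function of $r$
random measures, over distributions at total variation distance at most $r\beta(V)$.

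\begin{lemma} \label{decrement_lemma}
There is an absolute constant $\eta_0>0$ such that if $\err(V)<\eta_0\Delta(V)$, then
$$
\Delta(wV)\ \leq\ (1-\eta_0)\Delta(V)
$$
for some word $w$ in $\sS$ and $\fF$ having at most $306$ letters.
\end{lemma}

\noindent {\bf Proof of the lemma.} Write $\Delta=\Delta(V)>0$ and $k=300$, and suppose that
there is no such word. By (\ref{fibring}) and induction, a word with $r\leq306$ letters has
$|\Delta(wV)-\Delta|\leq(2^r-1)\eta_0\Delta$. So, if it has $a$ letters $\sS$ and $b$ letters
$\fF$, then
\begin{equation} \label{words}
H(wV)\ =\ H(V)+(a-b)\Delta+O(\eta_0\Delta).
\end{equation}

Take independent copies $X_\omega$ of $V$, indexed by $\omega\in\{0,1\}^k$, and condition
throughout on their side variables. Put
$$
S=\sum_\omega X_\omega,\qquad Z_t=\sum_{\omega:\ \omega_t=1}X_\omega,\qquad
U_t=Z_1+\cdots+Z_t.
$$
Conditioned on $S$, each $Z_t$ is a copy of the source $Y:=\fF\sS^{k-1}V$. By (\ref{words})
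and (\ref{invisible}),
$$
H(U_k|S)-H(U_1|S)\ \leq\ H(U_k)-H(Y)\ \leq\ 2\Delta+O(\eta_0\Delta).
$$
So we may fix $t\geq2$ with $H(U_t|S)-H(U_{t-1}|S)\leq2\Delta/299+O(\eta_0\Delta)$.

Pair off the indices $\omega$ that differ only in the $t$th coordinate, and let ${\bf R}$ be
the list of the corresponding pair sums. It determines both $S$ and $U_{t-1}$. Conditioned on
${\bf R}$, the variable $Z_t$ is a copy of $\sS^{k-1}\fF V$. Hence (\ref{words}) gives
\begin{equation} \label{nearly_indep}
I(Z_t;U_{t-1}|S)\ \leq\ H(Z_t|S)-H(Z_t|{\bf R})\ =\ O(\eta_0\Delta),
\end{equation}
and therefore
\begin{eqnarray}
I(Z_t;Z_t+U_{t-1}|S) &=& H(U_t|S)-H(U_{t-1}|S)+I(Z_t;U_{t-1}|S) \nonumber\\
&\leq& 2\Delta/299+O(\eta_0\Delta). \label{hidden}
\end{eqnarray}

Now take four independent copies $(Y_i,T_i)$ of the pair $(Z_t,U_{t-1})$, and include the four
copies of $S$ among the side variables. Put ${\bf Y}=(Y_1,\dots,Y_4)$ and
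$$
\Sigma=Y_1+\cdots+Y_4,\quad Y'=Y_1+Y_3,\quad Y''=Y_1+Y_4,\quad R=Y'+T_3-T_4.
$$
We estimate
$$
I({\bf Y};R\,|\,\Sigma)\ =\ I(Y'';R\,|\,\Sigma)+I({\bf Y};R\,|\,\Sigma,Y'')
$$
in two ways. The first term on the right is at most
$$
I(Y'';Y'|\Sigma)+I({\bf Y};T_3,T_4)\ =\ H(\fF\sS Y)-H(\sS\fF Y)+2I(Y_3;T_3),
$$
which is $O(\eta_0\Delta)$ by (\ref{words}) and (\ref{nearly_indep}). Since
$R=Y''+(Y_3+T_3)-(Y_4+T_4)$, the second term is at most $2I(Y_3;Y_3+T_3)$, which is bounded
by (\ref{hidden}).

On the other hand, let $W$ be the source $T_3-T_4$ conditioned on $Y_3$ and $Y_4$. Then
$$
I({\bf Y};R\,|\,\Sigma)\ \geq\ I({\bf Y};R\,|\,Y_1+Y_2,Y_3,Y_4)\ =\ \kappa(\fF Y\to W).
$$
So $\kappa(\fF Y\to W)\leq4\Delta/299+O(\eta_0\Delta)$. Applying (\ref{k2}) to $32$ copies of
$\fF Y$ gives
$$
H(\sS^5\fF Y)\ \leq\ H(W)+128\Delta/299+O(\eta_0\Delta).
$$
By (\ref{words}), the left side is $H(V)+(k+2)\Delta+O(\eta_0\Delta)$. But $T_3-T_4$ is a
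combination of $2^{k+1}$ copies of $V$, with integer coefficients of size at most $300$. So
(\ref{invisible}) and (\ref{words}) give $H(W)\leq H(V)+(k+1)\Delta+O(\eta_0\Delta)$. Thus
$\Delta\leq128\Delta/299+O(\eta_0\Delta)$, which is false for small $\eta_0$.
\hfill $\blacksquare$
\bigskip

Our next lemma says that if a near-subgroup is roughly invariant under many dilations, then
there is a source of about the same entropy that is very nearly invariant.

\begin{lemma} \label{median_lemma}
Let $\tau=1/(2r)$, where $r\geq2$ is an integer, let $0\leq\rho_0\leq H_0$ with $H_0>0$, and
let $\Gamma\subseteq\F^*$ be a finite set containing $1$. Suppose that $W$ is a source with
$$
H(W)\leq2H_0,\qquad\Delta(W)\leq\tau^2H_0,\qquad\rho(W,\gamma W)\leq\rho_0,
$$
the last for every product $\gamma$ of at most $3\tau^{-3}$ elements of $\Gamma$. Then there
is a source $M$ with
$$
|H(M)-H(W)|\ \leq\ 2\rho_0+8\tau^2H_0,\qquad\rho(M,aM)\ \leq\ 48\tau H_0
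\quad(a\in\Gamma).
$$
\end{lemma}

\noindent {\bf Proof of the lemma.} For a probability measure $\nu$ on these products, and for
$0\leq y\leq1/2$, put
$$
\Psi_{\nu,y}(M)=\E_{\gamma\sim\nu}\,\rho(\gamma W,M)+yH(M),\qquad
\psi_\nu(y)=\inf_M\Psi_{\nu,y}(M).
$$
Taking $M=W$ shows that $0\leq\psi_\nu(y)\leq\rho_0+yH(W)\leq2H_0$.

Let $\nu_a$ be the average of $\nu$ and its dilate by $a\in\Gamma$. Then
\begin{equation} \label{averaging}
\Psi_{\nu_a,y}(M)\ =\ \big(\Psi_{\nu,y}(M)+\Psi_{\nu,y}(a^{-1}M)\big)/2,
\end{equation}
so $\psi_{\nu_a}\geq\psi_\nu$. Start with the point mass at $1$, and replace $\nu$ by some
$\nu_a$ whenever this raises $\sum_{i=0}^r\psi_\nu(i\tau)$ by more than $\tau^2H_0$. The sum is
at most $2H_0/\tau$, so we stop after at most $2\tau^{-3}$ steps. We then have a measure $\nu$
with
\begin{equation} \label{stable}
\psi_{\nu_a}(i\tau)\ \leq\ \psi_\nu(i\tau)+\tau^2H_0\qquad(a\in\Gamma,\ 0\leq i\leq r).
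\end{equation}

From now on we drop $\nu$ from the notation. The function $\psi$ is non-decreasing. Also
$\psi(\tau)-\psi(0)\leq3\tau H_0$, because $\Psi_0(M)\geq H(M)-H(W)$ and $\psi(0)\leq\rho_0$.
Summing second differences, we find some $y=i\tau$, $0<i<r$, with
\begin{equation} \label{second_diff}
2\psi(y)-\psi(y-\tau)-\psi(y+\tau)\ \leq\ 3\tau H_0/(r-1)\ \leq\ 12\tau^2H_0.
\end{equation}

Call $M$ {\it good} if $\Psi_y(M)\leq\psi(y)+4\tau^2H_0$. We claim that any two good sources
$M,M'$ have $\rho(M,M')\leq24\tau H_0$. Put $M^+=M+M'$ and $M^-=\fF(M,M')$, so that
$$
H(M^+)+H(M^-)=H(M)+H(M'),\qquad H(M^+)-H(M^-)=\rho(M,M').
$$
For independent copies $W_1,W_2$ of $W$, the chain rule and (\ref{moves}) give
\begin{eqnarray*}
H(W_1+M)+H(W_2+M') &\geq& H(W_1+W_2+M+M')\\
&&\quad+\ H(W_1+M\,|\,W_1+W_2,\,M+M')\\
&\geq& H(W+M^+)+H(\fF W+M^-)\\
&\geq& H(W+M^+)+H(W+M^-)-2\Delta(W).
\end{eqnarray*}
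The same holds with $\gamma W$ in place of $W$. Hence
$$
\Psi_y(M^+)+\Psi_y(M^-)\ \leq\ \Psi_y(M)+\Psi_y(M')+4\Delta(W)\ \leq\ 2\psi(y)+12\tau^2H_0,
$$
and so
$$
\psi(y-\tau)+\psi(y+\tau)\ \leq\ \Psi_{y-\tau}(M^+)+\Psi_{y+\tau}(M^-)\ \leq\
2\psi(y)+12\tau^2H_0-\tau\rho(M,M').
$$
With (\ref{second_diff}), this proves the claim.

Fix a good $M$. Since $\Psi_y(M)\geq|H(M)-H(W)|+yH(M)$ and $y\leq1/2$, it satisfies the stated
bound on $|H(M)-H(W)|$. For $a\in\Gamma$, choose $M_a$ with
$\Psi_{\nu_a,y}(M_a)\leq\psi_{\nu_a}(y)+\tau^2H_0$. By (\ref{averaging}) and (\ref{stable}),
both $M_a$ and $a^{-1}M_a$ are good. Therefore
$$
\rho(M,aM)\ \leq\ \rho(M,M_a)+\rho(a^{-1}M_a,M)\ \leq\ 48\tau H_0.
$$
\hfill $\blacksquare$

\begin{lemma} \label{field_lemma}
Suppose that $A\subseteq\F^*$ is finite, contains $1$, generates $\F$, and has $|A|\geq3$. Let
$L\geq2$ be an integer, and let $M$ be a source with $\kappa(aM\to M)\leq\eps$ for all
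$a\in A\cup\{-1\}$. Then, with $P=\log(\min(|A|^{2L},|\F|)-1)$, we have
$$
H(M)\big(1-H(M)/P\big)\ \leq\ 2(4L)^4\eps+\log4.
$$
\end{lemma}

\noindent {\bf Proof of the lemma.} Write $\kappa(\lambda)=\kappa(\lambda M\to M)$. Then
$\kappa(1/\lambda)=\kappa(\lambda)$ for $\lambda\neq0$. By (\ref{k3}), (\ref{k4}) and
(\ref{k5}),
$$
\kappa(\lambda\lambda')\leq\kappa(\lambda)+\kappa(\lambda'),\qquad
\kappa(\lambda+\lambda')\leq\kappa(\lambda)+\kappa(\lambda')+\kappa(1).
$$
Let $S_r$ be the set of values of expressions formed by addition, multiplication and division
from at most $r$ entries in $A\cup\{-1\}$. It follows that $\kappa\leq2r\eps$ on $S_r$.

We claim that $|S_{9r}|\geq\min(|S_r|^2,|\F|)$. Let $Q$ be the set of ratios
$(s_1-s_2)/(s_3-s_4)$, with $s_i\in S_r$ and $s_3\neq s_4$. Suppose that $Q+1\subseteq Q$ and
$aQ\subseteq Q$ for all $a\in A$. As $Q$ is finite, it is then invariant under dilation by the
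group that $A$ generates, and hence under translation by every element of that group. So $Q$
contains the ring generated by $A$. This ring is then finite, hence is $\F$, and
$S_{9r}\supseteq Q=\F$. Otherwise, some $\xi\notin Q$ lies in $Q+1$ or in some $aQ$. The sums
$s+\xi s'$, with $s,s'\in S_r$, are then distinct, and they lie in $S_{6r+3}\subseteq S_{9r}$.
This proves the claim.

Iterating $u$ times, where $2L\leq2^u<4L$, we get a set $\Lambda\subseteq\F^*$ of $e^P$ elements
on which $\kappa\leq2(4L)^4\eps$.

It remains to bound the mean of $\kappa$ on $\Lambda$ from below. Let $X,X'$ be independent, with
laws $\mu,\mu'$, and let $\lambda$ be independent and uniform in $\Lambda$. Put $t=-\log\mu(X)$
and $t'=-\log\mu'(X')$. Let $\pi$ be the value at $X+\lambda X'$ of the conditional law of
$X+\lambda X'$ given $\lambda$. Then $\E\,\pi e^t\leq1$ and $\E\,\pi e^{t'}\leq1$. Two distinct
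pairs $(x,x')$ give the same value of $x+\lambda x'$ for at most one $\lambda$, so
$\E(\pi\,|\,X,X')\leq e^{-t-t'}+e^{-P}$. Thus if
$$
\phi\ :=\ \max\big(t,\ t',\ \min(t+t',P)\big),
$$
then $\E\,\pi e^\phi\leq4$, and Jensen's inequality gives
$$
H(X+\lambda X'\,|\,\lambda)\ =\ -\E\log\pi\ \geq\ \E\phi-\log4.
$$
Considering separately the cases $\max(t,t')\leq P$ and $\max(t,t')>P$, we see that
$\phi\geq t+t'-tt'/P$. Apply this to the conditional laws of two independent copies of $M$, and
average over the side variables. Then $t$ and $t'$ are independent, each with mean $H(M)$. So the
mean of $\kappa$ on $\Lambda$ is at least $H(M)-H(M)^2/P-\log4$.
\hfill $\blacksquare$

\section{Proof of Theorem \ref{main1}}

Dilating $A$, we may assume that $1\in A$, and we take $\F=\F_A$. Let $N=|A|$, and let
$x,x_1,x_2,\dots$ be independent and uniform in $A$. A {\it monomial of degree $K$} is an element
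$\pm a_1^{\pm1}\cdots a_K^{\pm1}$ with $a_i\in A$. Since $1\in A$, it is also a monomial of every
larger degree. A {\it standard sum of size $K$} is a random variable
$\gamma_1x_1+\cdots+\gamma_kx_k$, where $k\leq K$ and the $\gamma_i$ are fixed monomials of degree
$K$.

\begin{proposition} \label{main_prop}
There is an absolute integer constant $C_1$ with the following property. Let $L\geq2$ be an
integer, let $R=L^{C_1}$, and suppose that
$$
N\geq R,\qquad D\leq L\log N,\qquad D\leq(4/5)\log|\F|.
$$
Then some standard sum of size $R$ has entropy greater than $D$.
\end{proposition}

Let us see how this gives the theorem. Take $L=2m$, and let $D$ be the smaller of $(4/3)m\log N$
and $(4/5)\log|\F|$. Multiply the sum given by the proposition by the product of all its
denominators. Its values then lie in a translate of $B-B$, where $B=RA^{(n)}$ and $n=R^2+R+1$. So
$|B-B|\geq e^D$. Ruzsa's triangle inequality gives $|B||B-B|\leq|2B|^2$, and
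$|B|\geq|B-B|^{1/2}$. Hence
$$
|2B|\ \geq\ e^{3D/4}\ =\ \min\big(N^m,\ |\F|^{3/5}\big).
$$

If the minimum is $N^m$, we are done. If not, then $\F=\F_q$ is finite, and $B'=2B$ has
$|B'|\geq q^{3/5}$. For each non-trivial additive character $\chi$, the Cauchy--Schwarz inequality
gives $|\sum_{b,b'\in B'}\chi(bb')|\leq|B'|\sqrt q$. Since $(|B'|\sqrt q)^{11}<|B'|^{22}/q$, every
element of $\F$ is a sum of $11$ products $bb'$. So $44R^2A^{(2n)}=\F$. As $|hA^{(n)}|$ is
non-decreasing in both $h$ and $n$, the theorem follows in either case.
\bigskip

For the rest of this section we suppose that the proposition fails, so that
\begin{equation} \label{hyp}
\mbox{every standard sum of size $R$ has entropy at most $D$.}
\end{equation}
In particular $\log N\leq D$. No implied constant below depends on $C_1$, which is chosen last. So
$R$ and $N$ exceed every quantity of the form $L^{O(1)}$ that we meet.

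\subsection{Integer coefficients}

For $\lambda\in\F$, let $c_K(\lambda)$ be the least value of $\kappa(\lambda x\to Y)$ over standard
sums $Y$ of size $K$. This is non-increasing in $K$, and by (\ref{k5}),
\begin{equation} \label{subadd}
c_{K+K'}(\lambda+\lambda')\ \leq\ c_K(\lambda)+c_{K'}(\lambda').
\end{equation}
The increments of $H(x_1+\cdots+x_K)$ are non-increasing by (\ref{k1}). So (\ref{hyp}) gives
$\kappa(x\to x_1+\cdots+x_K)\leq D/K$ for $K<R$. By (\ref{k4}) and (\ref{k5}), if $\lambda$ is a sum
of at most $B$ monomials of degree $B$, then
\begin{equation} \label{short}
c_{BK}(\lambda)\ \leq\ BD/K\qquad(K<R).
\end{equation}
We call $\lambda$ {\it short} if it is such a sum with $B=L^{O(1)}$. The product of two short
elements is short. By (\ref{short}), we can make $c_K(\lambda)/D$ smaller than any given power of
$1/L$, for short $\lambda$, with $K=L^{O(1)}$.

\begin{lemma} \label{master_lemma}
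Let $j=L^{O(1)}$ be large, let $1\leq\ell\leq j/2$, and let $P_{k,i}$ be as in Lemma
\ref{chain_lemma}. Let $g$ be a monomial of degree $L^{O(1)}$ whose order is greater than $j$
(possibly infinite). Then there is $k\leq j-\ell$ such that, for all $\lambda\in\F$ and all $K$,
$$
c_{jK}\big(\lambda P_{k,k}(g)\big)\ \leq\ {4\ell D\over j}+\sum_{i=k+\ell}^jc_K\big(\lambda P_{k,i}(g)\big).
$$
\end{lemma}

\noindent {\bf Proof of the lemma.} Put $Z_k=\sum_{i=k}^jP_{0,i}(g)x_i$. Each $P_{0,i}(g)$ is short,
so there are standard sums $Y_i$ of size $L^{O(1)}$ with $\kappa(P_{0,i}(g)x\to Y_i)\leq D/(j+1)$. By
(\ref{k1}), (\ref{k2}) and (\ref{hyp}),
$$
H(Z_0)\ \leq\ H(Y_0+\cdots+Y_j)+D\ \leq\ 2D.
$$
As $H(Z_k)$ is non-increasing in $k$, the differences $H(Z_k)-H(Z_{k+\ell})$, $0\leq k\leq j-\ell$,
add up to at most $2\ell D$. So for some $k$ we have
$$
\kappa\big(P_{0,k}(g)x\to Z_{k+\ell}\big)\ \leq\ H(Z_k)-H(Z_{k+\ell})\ \leq\ 4\ell D/j.
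$$
The order of $g$ ensures that $\Pi_k(g)\neq0$. Dilating by $\lambda f_k^*(g)/\Pi_k(g)$ and using
(\ref{k4}), we get
$$
\kappa\Big(\lambda P_{k,k}(g)x\ \to\sum_{i=k+\ell}^j\lambda P_{k,i}(g)x_i\Big)\ \leq\ 4\ell D/j.
$$
Now apply (\ref{k3}), (\ref{k2}) and (\ref{k1}), taking as target the sum of the standard sums that
attain the $c_K(\lambda P_{k,i}(g))$.
\hfill $\blacksquare$

\begin{lemma} \label{integer_lemma}
Let $T=L^{O(1)}$ be a large integer. There is $K=L^{O(1)}$ such that every integer $Q$ with
$|Q|\leq e^T$ has $c_K(Q)\leq D/(10T)$.
\end{lemma}

\noindent {\bf Proof of the lemma.} We will cut $Q$ into pieces by a partition of unity on the
circle, show that each piece has moderate cost, and then improve ``moderate'' to ``negligible''.

Let $j=32LT$, and let $J=L^{O(1)}$ bound the degrees and lengths in Lemma \ref{chain_lemma}. Put
$\theta=1/(eJ^2)$ and $a_0=\lceil13/\theta\rceil$. A field has at most $s^2$ elements of order at most
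$s$, so we may fix $g\in A$ of order greater than $a_0j$. For each $1\leq a\leq a_0$, apply Lemma
\ref{master_lemma} to $g^a$, with $\ell=T$. With the resulting $k=k(a)$, define
$$
G_a(z)=P_{k,k}(z^a),\qquad G_{a,i}(z)=P_{k,i}(z^a)\quad(k+T\leq i\leq j).
$$
Dividing a polynomial by $1-z$ multiplies its length by at most its degree. So for $z$ on the unit
circle with $|z^a-1|\leq\theta$, we have
\begin{equation} \label{near}
|1-G_a(z)|\leq1/e,\qquad|G_{a,i}(z)|\leq J(J\theta)^T\leq Je^{-T}.
\end{equation}

By Dirichlet's theorem, we can partition the circle into measurable sets $E_1,\dots,E_{a_0}$, each
symmetric under conjugation, with $|z^a-1|\leq\theta/2$ on $E_a$. Let $\chi_a$ be the convolution of
the indicator of $E_a$ with the multiple of $|1+z|^{2n}$ that has integral $1$. These are Laurent
polynomials with real coefficients, and on the circle $\chi_a\geq0$ and $\sum_a\chi_a=1$. The mass of
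the kernel outside $|z-1|\leq\theta/(2a_0)$ is $O(\sqrt n\,e^{-n\theta^2/(16a_0^2)})$. So for a suitable
$n=L^{O(1)}$ we have
\begin{equation} \label{far}
\chi_a(z)\ \leq\ e^{-T}(2J)^{-2T}\quad{\rm whenever}\quad|z^a-1|>\theta.
\end{equation}
Put
$$
\tilde w_a\ =\ Q\chi_a\sum_{r=0}^{T-1}(1-G_a)^r.
$$
Then $Q\chi_a-\tilde w_aG_a=Q\chi_a(1-G_a)^T$. By (\ref{near}) and (\ref{far}), on the whole circle,
$$
|Q\chi_a-\tilde w_aG_a|\leq1,\qquad|\tilde w_aG_{a,i}|\leq2J.
$$
Let $w_a$ be obtained from $\tilde w_a$ by rounding each coefficient to a nearest integer. All degrees
are $L^{O(1)}$. Hence the integer Laurent polynomials $w_aG_{a,i}$ and $Q-\sum_aw_aG_a$ are bounded by
$L^{O(1)}$ on the circle, and so have length $L^{O(1)}$. Their values at $g$ are therefore short.

Set $\lambda_a=w_a(g)G_a(g)$. Then $Q-\sum_a\lambda_a$ is short. Since $4TD/j\leq(\log N)/8$, Lemma
\ref{master_lemma} with $\lambda=w_a(g)$, together with (\ref{short}), gives
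\begin{equation} \label{moderate}
c_{K_1}(\lambda_a)\ \leq\ (\log N)/2
\end{equation}
for some $K_1=L^{O(1)}$.
\bigskip

Fix $a$, and let $Y$ be a standard sum attaining (\ref{moderate}). Then
$H(x\,|\,\lambda_ax+Y)\geq(\log N)/2$, so some value of $\lambda_ax+Y$ arises from at least $\sqrt N$
different values of $x$. If $b,b'\in A$ are two of these, then $\lambda_a(b'-b)$ is a difference of two
values of $Y$. Let $j'=100a_0T$. Since $\sqrt N>j'^2$, we can choose $b,b'$ so that $g'=b/b'$ has order
greater than $j'$. Thus
$$
(1-g')\lambda_a\quad{\rm is\ short.}
$$

Apply Lemma \ref{master_lemma} to $g'$, with $j'$ in place of $j$ and with $\ell=1$. Write $P'_{k,i}$ for
the polynomials belonging to $j'$. Each of $1-P'_{k,k}$ and $P'_{k,i}$, $i>k$, is $1-z$ times an integer
polynomial of degree and length $L^{O(1)}$. So the elements $\lambda_a(1-P'_{k,k}(g'))$ and
$\lambda_aP'_{k,i}(g')$ are all short. By Lemma \ref{master_lemma}, (\ref{subadd}) and (\ref{short}), we
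get
$$
c_{K_2}(\lambda_a)\ \leq\ 5D/j'
$$
for some $K_2=L^{O(1)}$. These bounds add up to $D/(20T)$ as $a$ varies. One more use of (\ref{subadd})
and (\ref{short}), for the short remainder $Q-\sum_a\lambda_a$, completes the proof.
\hfill $\blacksquare$

\subsection{Completion of the proof}

Let ${\cal M}_t$ be the set of elements $c\gamma$, where $c$ is a positive integer with $c\leq e^t$, and
$\gamma$ is a monomial of degree $t$. Note that ${\cal M}_t{\cal M}_{t'}\subseteq{\cal M}_{t+t'}$. Let
$\Phi(k,t)$ be the largest entropy of a sum $\lambda_1x_1+\cdots+\lambda_kx_k$ with all
$\lambda_i\in{\cal M}_t$. Given any large $T=L^{O(1)}$, Lemma \ref{integer_lemma} and (\ref{k4}) provide,
for each $\lambda_i\in{\cal M}_T$, a standard sum $Y_i$ of size $L^{O(1)}$ with
$\kappa(\lambda_ix\to Y_i)\leq D/(10T)$. By (\ref{k1}), (\ref{k2}) and (\ref{hyp}), it follows that
\begin{equation} \label{phi_bound}
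\Phi(k,t)\ \leq\ 1.1\,D\quad{\rm whenever}\quad k,t\leq L^{O(1)}.
\end{equation}

We choose the remaining parameters in the following order. First, $\eta>0$ is a small absolute constant.
Next, $S=O(\log L)$ is an integer with $(1+\eta)^S>1.1L$. Then $\tau=1/(2r)$, where $r$ is a large
constant multiple of $L^4$. Then $B=L^{O(1)}$ is an integer, to be specified below. Finally,
$t_0=L^{O(1)}$ is an integer exceeding $3\tau^{-3}$ and a large constant multiple of $B$.

We have $\Phi(1,0)=\log N\geq D/L$. So by (\ref{phi_bound}) there is $s<S$ with
$$
\Phi(2^{s+1},(s+1)t_0)\ \leq\ (1+\eta)\,\Phi(2^s,st_0).
$$
Let $X$ be a sum attaining $\Phi(2^s,st_0)$, and put $H_0=H(X)$. Then $\log N\leq H_0\leq1.1D$, and
\begin{equation} \label{rough}
H(\lambda X+\lambda'X)\ \leq\ (1+\eta)H_0\quad{\rm for\ all}\quad\lambda,\lambda'\in{\cal M}_{t_0},
\end{equation}
where the two copies of $X$ are independent.

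Let $V$ be the source $cX$, with side variable
$$
c\ =\ \pm\prod_\ell\ell^{e_\ell}.
$$
Here $\ell$ runs over the primes up to $300$ other than the characteristic of $\F$, and the sign and the
exponents $e_\ell\in\{0,\dots,B-1\}$ are independent and uniform. Then $c\in{\cal M}_{t_0}$, so
(\ref{rough}) gives
$$
\Delta(V)\leq\eta H_0,\qquad\rho(X,V)\leq2\eta H_0.
$$
An integer up to $300$ has at most $8$ prime factors, so $\beta(V)\leq8/B$. Also, $X$ takes at most
$N^{2^S}$ values. Hence $\err(V)\leq2^{S+3}H_0/B$.

Now apply Lemma \ref{decrement_lemma} repeatedly, stopping as soon as we reach a source $W$ with
$\Delta(W)\leq\tau^2H_0$. This takes $O(\log L)$ rounds, and each round multiplies $\err$ by at most
$4^{306}$. So we can fix $B=L^{O(1)}$ large enough that $\err<\eta_0\tau^2H_0$ throughout, which is what
the lemma requires.

By (\ref{fibring}), each letter at most doubles $\Delta$. So by (\ref{moves}), a round that starts from
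$V'$ moves it a distance $O(\Delta(V'))$. The values of $\Delta$ at the starts of the rounds decrease
geometrically, and therefore $\rho(X,W)=O(\eta H_0)$. With (\ref{rough}), this gives
$$
|H(W)-H_0|\leq\rho_0\quad{\rm and}\quad\rho(W,\gamma W)\leq\rho_0
$$
for all monomials $\gamma$ of degree $t_0$, where $\rho_0=O(\eta H_0)$. The implied constant does not
depend on $\eta$, and we fix $\eta$ so that $\rho_0\leq H_0/400$.

Lemma \ref{median_lemma}, with $\Gamma=A\cup\{-1\}$, now produces a source $M$ with
$$
|H(M)-H_0|\leq H_0/100,\qquad\kappa(aM\to M)\leq\rho(M,aM)\leq48\tau H_0\quad(a\in\Gamma).
$$
Apply Lemma \ref{field_lemma} to $M$. Since $N^{2L}\geq e^{2D}$, $|\F|\geq e^{5D/4}$, and $D\geq\log N$ is
large, the parameter $P$ there is at least $1.24D$. On the other hand, $H(M)\leq1.12D$. So the lemma gives
$$
0.08\,H_0\ \leq\ 96(4L)^4\tau H_0+\log4.
$$
By the choice of $\tau$, the first term on the right is at most $0.01H_0$. As $H_0\geq\log N$ is large,
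this is a contradiction. It proves Proposition \ref{main_prop}, and with it Theorem \ref{main1}.

\section{Proof of Theorem \ref{main2}}

Let $C$ be the constant of Theorem \ref{main1}, which we may take to be an integer with $C\geq4$. The
hypothesis gives $|G|\geq3$, so $\log|G|\geq1$. Put $m=\lceil\log q/\log|G|\rceil$. Then
$$
2\ \leq\ m\ \leq\ {2\log q\over\log|G|}\ \leq\ 2\log q,
$$
and therefore $|G|\geq m^C$. We also have $|G|^m\geq q$, and $\F_G=\F_q$ because $G$ lies in no proper
subfield. Take $h=m^C$. Since $G^{(h)}=G$, Theorem \ref{main1} gives $|hG|\geq q$, which is what we wanted.

\end{document}
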